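# On the irreducibility of Euler polynomials and Bernoulli polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E_n(x)$ and $B_n(x)$ be the Euler and Bernoulli polynomials. We show that $E_n(x)/(2x-1)$ is irreducible over $\mathbb Q$ for every odd $n\ge3$ with $n\ne5$, and that $E_n(x)/(x^2-x)$ is irreducible over $\mathbb Q$ for every even $n\ge4$. This settles the factorization problem for Euler polynomials, which goes back to Carlitz and Brillhart. We also prove that $B_n(x)/(x(x-\frac12)(x-1))$ is irreducible for at least $23/48$ of the odd $n$, in the sense of lower density.

*2020 Mathematics Subject Classification:* Primary 11B68; Secondary 11R09, 12E05.

## 1. Introduction

The Euler numbers $E_n$ and the Euler polynomials $E_n(x)$ have the generating functions
$$\sum_{n=0}^\infty E_n\frac{t^n}{n!}=\frac{2e^t}{e^{2t}+1},\qquad \sum_{n=0}^\infty E_n(x)\frac{t^n}{n!}=\frac{2e^{xt}}{e^t+1}.$$
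Thus $E_n=2^nE_n(1/2)$ is an integer, which vanishes for odd $n$, and
$$E_n(x+1)+E_n(x)=2x^n,\qquad E_n(1-x)=(-1)^nE_n(x).\tag{1.1}$$
It follows that $2x-1$ divides $E_n(x)$ for odd $n$, and that $x^2-x$ divides $E_n(x)$ for even $n>0$. One further factorization is
$$E_5(x)=\left(x-\tfrac12\right)(x^2-x-1)^2.$$

In 1952 Carlitz [C] took up the question of whether the remaining factors are irreducible. He proved, for example, that $E_p(x)/(2x-1)$ is irreducible for primes $p\equiv3\pmod4$. In 1969 Brillhart [B] determined the rational zeros of the Euler polynomials and showed that only $E_5(x)$ has a multiple zero. To our knowledge, irreducibility has been known only for special sets of indices, of density zero. Our first theorem covers every index.

**Theorem 1.1.** (i) *If $n\ge3$ is odd and $n\neq5$, then $E_n(x)/(2x-1)$ is irreducible over $\mathbb Q$.*

(ii) *If $n\ge4$ is even, then $E_n(x)/(x^2-x)$ is irreducible over $\mathbb Q$.*

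**Corollary 1.1.** *If $1\le m<n$ and $(m,n)\ne(4,5)$, then $E_m(x)$ and $E_n(x)$ have no common zero outside $\{0,1/2,1\}$.*

*Proof.* For $n\ge3$ the polynomial $E_n(x)$ has just one monic nonlinear irreducible factor. Its degree is $2\lfloor(n-1)/2\rfloor$ if $n\ne5$, and it is $x^2-x-1$ if $n=5$. So only the pairs $(3,5)$ and $(2j-1,2j)$ need attention. The quadratic factor of $E_3(x)$ is $x^2-x-1/2$. Also $E_{2j}'(x)=2jE_{2j-1}(x)$, and $E_{2j}(x)$ has simple zeros by Theorem 1.1. ∎

The Bernoulli polynomials are given by $\sum_{n\ge0}B_n(x)t^n/n!=te^{xt}/(e^t-1)$, and $B_n=B_n(0)$. They satisfy
$$B_n(x+1)-B_n(x)=nx^{n-1},\qquad B_n(1-x)=(-1)^nB_n(x).\tag{1.2}$$
For odd $n\ge3$ they vanish at $0$, $1/2$ and $1$, and we put
$$\widetilde B_n(x)=\frac{B_n(x)}{x(x-\frac12)(x-1)}.$$
Up to a shift and a constant, this is the nontrivial factor of the power sum $1^{n-1}+2^{n-1}+\cdots+x^{n-1}$. It can be reducible, since $x^2-x-1$ divides $\widetilde B_{11}(x)$ (see [B]).

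Carlitz [C] and Kimura [K] found large irreducible factors of Bernoulli polynomials by working at a single prime. Positive-proportion theorems are known for the higher-order polynomials $B_n^{(n)}(x)$ and $E_n^{(n)}(x)$ (see [AF] and [FL]), but we know of none for $B_n(x)$ itself.

**Theorem 1.2.** (i) *For every sufficiently large odd $n$, the polynomial $\widetilde B_n(x)$ has an irreducible factor of degree at least $n-3-2\sqrt n$.*

(ii) *As $X\to\infty$, at least $(23/48-o(1))X/2$ of the odd integers $n\le X$ have $\widetilde B_n(x)$ irreducible over $\mathbb Q$.*

Theorem 1.2 is only a partial answer for Bernoulli polynomials, and we prove nothing about those of even index.

We use a classical identity, a $q$-analogue of which was given by Pan and Sun [PS, Lemma 2.1]. Instead of using the defining recursion, they multiplied the generating function of the $q$-Euler numbers by a $q$-analogue of $1+e^{2t}$. At $q=1$ this gives
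$$E_n+\sum_{k=0}^n2^k\binom nkE_{n-k}=2,\tag{1.3}$$
which is a case of (1.1). They read congruences for the numbers from this recursion. We read it as a divisibility constraint on the factors of a polynomial: for odd $n$, it forces every monic factor of $\sum_k\binom nkE_{n-k}x^{k-1}$ to take the value $\pm1$ at $x=2$. Each factor must then have a zero near $2$, and there is only one such zero. The last step is the argument behind Perron's criterion [P]. We locate the zeros by an explicit form of the trigonometric approximation studied by Dilcher [D].

Section 2 contains the proof of Theorem 1.1. In Section 3 we show that all factors of $\widetilde B_n(x)$ but one have small degree and large zeros. Theorem 1.2 is deduced from this in Section 4. Zeros are always counted with multiplicity.

## 2. Proof of Theorem 1.1

Set
$$P_n(x)=2^nE_n\left(\frac{x+1}2\right)=\sum_{k=0}^n\binom nkE_{n-k}x^k\in\mathbb Z[x].$$

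**Lemma 2.1.** (i) *For odd $n$, the polynomial $P_n(x)/x$ is monic, lies in $\mathbb Z[x]$, and takes the value $1$ at $x=2$.*

(ii) *For even $n\ge2$ we have $E_n(x)=(x^2-x)G_n(x^2-x)$, where $G_n(y)\in\mathbb Z[y]$ is monic and $G_n(2)=1$.*

*Proof.* (i) Since $E_n=0$, identity (1.3) says that $P_n(2)=2$.

(ii) The coefficients of $E_n(x)$ are the numbers $\binom nkE_k(0)$. We have $2^kE_k(0)=P_k(-1)\in\mathbb Z$. By the von Staudt–Clausen theorem and Fermat's little theorem, we also have
$$(k+1)E_k(0)=2(1-2^{k+1})B_{k+1}\in\mathbb Z.$$
As $(n+1)\binom nk=(k+1)\binom{n+1}{k+1}$, the denominator of $\binom nkE_k(0)$ divides both $2^k$ and the odd number $n+1$. Hence $E_n(x)\in\mathbb Z[x]$.

This monic polynomial is invariant under $x\mapsto1-x$, so it is a monic polynomial in $x^2-x$ over $\mathbb Z$. Finally, (1.1) gives $E_n(0)=E_n(1)=0$ and $E_n(2)=2$. ∎

**Lemma 2.2.** *Let $f\in\mathbb Z[x]$ be monic and nonconstant with $f(2)=1$. If $f$ has at most one zero in the disc $|x-2|\le1$, then $f$ is irreducible over $\mathbb Q$.*

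*Proof.* A nonconstant monic factor $g$ lies in $\mathbb Z[x]$, so $|g(2)|=1$. Since $|g(2)|$ is the product of the distances from $2$ to the zeros of $g$, one of these zeros lies in the disc. So $f$ cannot be a product of two such factors. ∎

Put $K_n=4\,n!/\pi^{n+1}$.

**Lemma 2.3.** *For $n\ge1$ and $z\in\mathbb C$,*
$$\left|E_n(z)-K_n\sin\left(\pi z-\frac{n\pi}2\right)\right|\le|z|^n+3^{-n}K_n\cosh(3\pi|z|).\tag{2.1}$$

*Proof.* Let $\lambda(s)=1+3^{-s}+5^{-s}+\cdots$. Euler's evaluation of $\zeta(2k)$ gives
$$E_j(0)=-K_j\lambda(j+1)\sin\frac{j\pi}2\qquad(j\ge1).$$
So for $k<n$ the coefficient of $z^k$ in $E_n(z)$ is
$$K_n\lambda(n-k+1)\frac{\pi^k}{k!}\sin\frac{(k-n)\pi}2.$$
For every $k$, the coefficient of $z^k$ in $K_n\sin(\pi z-n\pi/2)$ is the same expression with the factor $\lambda(n-k+1)$ omitted.

For $s\ge2$ we have $\lambda(s)-1\le3^{2-s}(\pi^2/8-1)<3^{1-s}$. Hence, for each $k\neq n$, the two coefficients differ by at most $K_n3^{k-n}\pi^k/k!$, and they both vanish if $k\equiv n\pmod 2$. At $k=n$ they differ by $1$. Summing over $k$ gives (2.1). ∎

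**Lemma 2.4.** (i) *For odd $n\ge7$, $P_n(x)$ has exactly one zero in $|x-2|\le1$.*

(ii) *For even $n\ge12$, $E_n(x)$ has exactly one zero in $|x-2|\le1/2$.*

(iii) *For even $n\ge18$, $E_n(x)$ has exactly three zeros in $|x-2|\le6/5$.*

*Proof.* The product formula for the sine gives $|\sin\pi u|\ge|\sin(\pi|u|)|$. Note also that $K_{n+1}/K_n=(n+1)/\pi$.

(i) We have
$$P_7(2+z)=2+441z+42z^2-105z^3+70z^4+63z^5+14z^6+z^7.$$
The absolute values of the coefficients other than $441$ sum to $297$, so Rouché's theorem settles $n=7$.

Let $n\ge9$. We must count the zeros of $E_n(3/2+u)$ in $|u|\le1/2$. Put $z=1/2+u$, so that $E_n(3/2+u)=2z^n-E_n(z)$. On the circle $|u|=1/2$ we have $|z|\le1$. By (2.1), with a sign depending only on $n$,
$$\left|\frac{E_n(3/2+u)}{K_n}\pm\sin\pi u\right|\le\frac3{K_9}+\frac{\cosh3\pi}{3^9}<\frac3{15}+\frac{6200}{19683}<1\le|\sin\pi u|.$$
Now apply Rouché's theorem.

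(ii), (iii) Using (1.1) twice,$$E_n(2+u)=2(1+u)^n-2u^n+E_n(u).$$
Hence on $|u|=\rho$,
$$\left|\frac{E_n(2+u)}{K_n}\pm\sin\pi u\right|\le\delta_n(\rho):=\frac{2(1+\rho)^n+3\rho^n}{K_n}+\frac{\cosh3\pi\rho}{3^n}.$$
For $\rho\le6/5$ and $n\ge12$, the quantity $\delta_n(\rho)$ decreases with $n$. From $K_{12}>659$ and $K_{18}>9\cdot10^6$ we get
$$\delta_{12}(1/2)<\frac{260}{659}+0.001<1,$$
$$\delta_{18}(6/5)<\frac{2.92\cdot10^6}{9\cdot10^6}+0.001<0.58<\left|\sin\frac{6\pi}5\right|.$$
The function $\sin\pi u$ has one zero in $|u|\le1/2$ and three in $|u|\le6/5$, so Rouché's theorem gives both claims. ∎

*Proof of Theorem 1.1.* (i) It suffices to show that $P_n(x)/x$ is irreducible. For $n=3$ it equals $x^2-3$. For $n\ge7$, combine Lemmas 2.1(i), 2.2 and 2.4(i).

(ii) We first show that $G_n(y)$ is irreducible. The first four cases are
$$G_4=y-1,\qquad G_6=y^2-3y+3,\qquad G_8=y^3-6y^2+17y-17,$$
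$$G_{10}=y^4-10y^3+55y^2-155y+155.$$
Eisenstein's criterion applies to $G_6$ at $3$ and to $G_{10}$ at $5$, while $G_8\equiv y^3+y+1$ is irreducible modulo $2$.

Let $n\ge12$, and let $y$ be a zero of $G_n$ with $|y-2|\le1$. Write $y=x^2-x$ with $\operatorname{Re}x\ge1/2$, and put $r=|x-2|$. Then $|x+1|\ge\max(r,3-r)$, so
$$1\ge|y-2|=r|x+1|\ge r\max(r,3-r).$$
This forces $r\le1/2$. By Lemma 2.4(ii) there is at most one such $y$, and it is a simple zero. Thus $G_n$ is irreducible by Lemmas 2.1(ii) and 2.2.

Now put $d=\deg G_n=n/2-1$, and suppose that $F(x)=G_n(x^2-x)$ is reducible. If $\beta$ is a zero of $F$, then $\mathbb Q(\beta)$ has degree at most $2$ over the field $\mathbb Q(\beta^2-\beta)$, which has degree $d$. As $F$ is reducible, the two fields coincide. So the zeros of the minimal polynomial $g\in\mathbb Z[x]$ of $\beta$ are mapped bijectively onto those of $G_n$ by $x\mapsto x^2-x$. Therefore
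$$F(x)=(-1)^dg(x)g(1-x).\tag{2.2}$$

Since $F(1/2)=-2^{2-n}E_n$, it follows that $|E_n|$ is a square. For $n=4,6,\dots,16$ the values of $|E_n|$ are
$$5,\quad61,\quad1385,\quad50521,\quad2702765,\quad199360981,\quad19391512145.$$
Four of these are divisible by $5$ but not by $25$. Two others are congruent to $5$ modulo $8$, and $224^2<50521<225^2$. Hence $n\ge18$.

Let $\theta$ be the zero of $E_n(x)$ with $|\theta-2|\le1/2$. It is a simple zero of $F$. Replacing $g(x)$ by $(-1)^dg(1-x)$ if necessary, we may assume that $g(\theta)\ne0$ and $g(1-\theta)=0$. The zero $1-\theta$ is at distance at least $5/2$ from $2$.

Two of the three zeros in Lemma 2.4(iii) are $1$ and $\theta$. So $g$ has at most one zero in $|x-2|\le6/5$, and such a zero is at distance more than $1/2$ from $2$. Consequently
$$|g(2)|>\frac52\cdot\frac12>1.$$
But $g(2)$ divides $F(2)=G_n(2)=1$. This contradiction completes the proof. ∎

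*Remark 2.1.* Let $\mathcal E_n(q)\in\mathbb Z[q]$ denote the $q$-Euler numbers of [PS]. For odd $n\ge3$ with $n\ne5$, the polynomial $\sum_{k=1}^n\binom nk_q\mathcal E_{n-k}(q)x^{k-1}$ is irreducible over $\mathbb Q(q)$. Indeed, it is monic over $\mathbb Z[q]$ and specializes to $P_n(x)/x$ at $q=1$.

## 3. An Auxiliary Theorem

From now on $n$ is odd, and $v_p$ is the $p$-adic valuation, extended to $\overline{\mathbb Q}_p$. Put
$$T=\{2,\,-1,\,3/2,\,-1/2\}.$$
The counterpart of (1.3) is the following consequence of (1.2):
$$B_n(2)=-B_n(-1)=n,\qquad B_n(3/2)=-B_n(-1/2)=2^{1-n}n.\tag{3.1}$$
Let $D$ be the least positive integer with $DB_n(x)\in\mathbb Z[x]$. It is squarefree by the von Staudt–Clausen theorem.

**Theorem 3.1.** *For every sufficiently large odd $n$ we can write $\widetilde B_n(x)=\mu(x)g(x)$, with $\mu,g\in\mathbb Q[x]$ monic and $\mu$ irreducible, so that $m=\deg g\le2\sqrt n$ and*
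$$|g(t)|\ge(n/60)^m,\qquad v_p(g(t))\le v_p(2Dn)\tag{3.2}$$
*for all $t\in T$ and all primes $p$.*

*Proof.* (i) We begin with the bound
$$\log D\le(1+o(1))\sqrt n\log n.\tag{3.3}$$
(The digit argument below is that of Kellner and Sondow [KS]; sharper estimates are in [BLMS].)

The primes up to $\sqrt n$ contribute $O(\sqrt n)$ to $\log D$. Let $p>\sqrt n$ divide $D$, and write $n=ap+b$ with $0\le b<p$, so that $0\le a<\sqrt n$. There is some $k$ with $0<k\le n$, $(p-1)\mid k$ and $p\nmid\binom nk$. The base $p$ digit sum of $k$ is a positive multiple of $p-1$, so Lucas's theorem gives $a+b\ge p-1$. Thus
$$n+1\le(a+1)p\le n+a+1,$$
and $p$ is determined by $a$. This proves (3.3).

(ii) Next we locate the zeros of $B_n(x)$. For $|x|\ge n$,
$$|x^{-n}B_n(x)-1|\le\sum_{j\ge1}\frac{|B_j|}{j!}<1,$$
so all zeros satisfy $|x|<n$.

Put $L=2\,n!/(2\pi)^n$. For $j\ge2$ we have $B_j=-2\,j!\,(2\pi)^{-j}\zeta(j)\cos(j\pi/2)$ and $\zeta(j)=1+O(2^{-j})$. Hence, for every $k\ge0$, the coefficient of $x^k$ in
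$$B_n(x)/L+\cos(2\pi x-n\pi/2)$$
is $O(2^{k-n}(2\pi)^k/k!)$, with an absolute implied constant. Therefore, for $|x|\le n/40$,
$$B_n(x)/L=\pm\sin2\pi x+O(2^{-n}e^{4\pi|x|})=\pm\sin2\pi x+O(e^{-0.37n}).$$
Moreover $|\sin2\pi x|\ge4\operatorname{dist}(x,\frac12\mathbb Z)$. For large $n$ we obtain two facts, the second by Rouché's theorem.

(a) Every zero with $|x|\le n/50$ lies within $e^{-n/3}$ of a point of $\frac12\mathbb Z$.

(b) For each $h\in\frac12\mathbb Z$ with $|h|\le n/45$, there is exactly one zero in $|x-h|\le1/4$.

Let $\mu$ be the minimal polynomial of the zero near $2$, and put $g=\widetilde B_n/\mu$.

(iii) By Gauss's lemma there is a positive divisor $c$ of $D$ such that $cg$ lies in $\mathbb Z[x]$ and divides $DB_n(x)$ in that ring. Let $t\in T$, and let $e\in\{1,2\}$ be its denominator. The integer $e^mc\,g(t)$ divides $e^nDB_n(t)$, which divides $2Dn$ by (3.1). This proves the second inequality in (3.2), and also
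$$|g(t)|\le2Dn.\tag{3.4}$$

By (a) and (b), $g$ has no zero in $|x-2|\le1/4$ and at most nine zeros in $|x-2|\le2$. So $|g(2)|\ge4^{-9}2^{m-9}$, and (3.3) and (3.4) give $m=O(\sqrt n\log n)$.

Suppose that $g$ has a zero with $|x|\le n/50$, and let $h\in\frac12\mathbb Z$ be within $e^{-n/3}$ of it. By (b), $h\notin\{0,1/2,1\}$, because these three zeros of $B_n(x)$ have been divided out. By (1.2), $B_n(h)$ is then $\pm n$ times a nonempty sum of positive numbers. Hence $2^mc\,g(h)$ is a nonzero integer, and
$$1\le|2^mc\,g(h)|\le2^mD(2n)^{m-1}e^{-n/3}.$$
This is impossible for large $n$.

Thus all zeros of $g$ have modulus greater than $n/50$, which gives the first inequality in (3.2). Comparing it with (3.3) and (3.4), we get $m\le(1+o(1))\sqrt n$. ∎

## 4. Proof of Theorem 1.2

We keep the notation of Theorem 3.1. For an odd prime $p$, let $r_p$ be the least positive integer with $(p-1)\mid(n-r_p)$. Then $r_p$ is odd and $r_p<p$.

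**Lemma 4.1.** (i) *For every odd prime $p$ we have $v_p(g(2))\le2m/r_p$.*

(ii) *For every prime $p\nmid30n$ we have*
$$\sum_{t\in T}v_p(g(t))\le\min\left(4,\lfloor m/r_p\rfloor\right).$$

*Proof.* For integers $j\ge1$ and $t\ge0$, the difference $B_j(t)-B_j$ is an integer by (1.2). By continuity it lies in $\mathbb Z_p$ for every $t\in\mathbb Z_p$. So for $t\in T$ we have $v_p(B_j(t))\ge-1$, and $v_p(B_j(t))\ge0$ unless $j$ is a positive multiple of $p-1$. Write
$$\frac{B_n(t+z)}{B_n(t)}=1+\sum_{i=1}^nc_iz^i,\qquad c_i=\binom ni\frac{B_{n-i}(t)}{B_n(t)}.$$

(i) For $t=2$ we have $c_i=\frac1i\binom{n-1}{i-1}B_{n-i}(2)$. Hence $-v_p(c_i)/i$ is at most $0$ for $i<r_p$, and at most $1/r_p$ for $r_p\le i<p$. For $i\ge p$ it is at most $(1+v_p(i))/i\le2/p$.

Any zero $z$ satisfies $v_p(c_iz^i)\le0$ for some $i\ge1$, so $v_p(z)\le2/r_p$. Now sum over the $m$ zeros of $g(2+z)$.

(ii) Here $B_n(t)$ is a $p$-adic unit. So $v_p(c_i)\ge-1$ for all $i$, and $v_p(c_i)\ge0$ for $i<r_p$. If all $c_i$ are $p$-integral, no zero $z$ has positive valuation. Otherwise let $i_0\ge r_p$ be the least index with $v_p(c_{i_0})=-1$. By the Newton polygon, exactly $i_0$ zeros have positive valuation, and each of them has valuation $1/i_0$.

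As $v_p(g(t))$ is an integer, it is at most $1$. It can equal $1$ only if $g$ has at least $r_p$ zeros $\beta$ with $v_p(\beta-t)>0$. The four elements of $T$ are incongruent modulo $p$, since $p\ge7$. So these sets of zeros are disjoint for different $t$, and the bound follows. ∎

For even $N>0$ put
$$f(N)=\sum_{(p-1)\mid N}\log p,$$
where $p$ runs over primes. For odd $n\ge3$ put
$$f^*(n)=\max_{1\le J<n/2}\frac{f(n-1)+f(n-3)+\cdots+f(n-2J+1)}J.$$
The next lemma is the usual covering proof of the Hardy–Littlewood maximal inequality.

**Lemma 4.2.** *For $\Lambda>0$, the number of odd $n\le X$ with $f^*(n)\ge\Lambda$ is at most $(1+o(1))X\log X/\Lambda$, where $o(1)\to0$ as $X\to\infty$, uniformly in $\Lambda$.*

*Proof.* Take the largest such $n$, and a value $J$ attaining $f^*(n)$. Discard the $J$ odd numbers $n,n-2,\dots,n-2J+2$, and repeat with the largest such number that remains. The resulting blocks $\{n-1,n-3,\dots,n-2J+1\}$ are disjoint, and on each of them $f$ has sum at least $\Lambda J$. So $\Lambda$ times the required number is at most
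$$\sum_{\substack{N\le X\\2\mid N}}f(N)\le X\sum_{p\le X+1}\frac{\log p}{p-1}=(1+o(1))X\log X.\qquad∎$$

We also use a theorem of Erdős and Wagstaff [EW]: *for each $\eta>0$ there is a $Y$ such that the positive integers having a divisor $p-1>Y$, with $p$ prime, form a set of upper density at most $\eta$.*

*Proof of Theorem 1.2.* Part (i) is contained in Theorem 3.1. For (ii) we must bound the number of odd $n\le X$ with $m\ge1$. Fix a small $\varepsilon>0$, and let $m_0$ be an integer that is large in terms of $\varepsilon$.

Suppose first that $1\le m\le m_0$. By Lemma 4.1(i), an odd prime $p$ can divide the numerator of $g(2)$ only if $r_p\le2m_0$, and its exponent is then at most $2m_0$. Also $v_2(g(2))\le2$ by (3.2). Therefore
$$\log\frac n{60}\le\log|g(2)|\le\log4+2m_0\sum_{\substack{1\le i\le2m_0\\2\nmid i}}f(n-i).$$
By the Erdős–Wagstaff theorem, the right-hand side is bounded as $n$ runs outside a set of arbitrarily small upper density. So this case occurs for only $o(X)$ odd integers $n\le X$.

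Now suppose that $m>m_0$. We expand $\sum_{t\in T}\log|g(t)|$ as a sum over primes. By (3.2), and because $D$ is squarefree, the primes dividing $30n$ contribute at most $4\log(60n^2)$. For the other primes we use Lemma 4.1(ii), noting that $\min(4,\lfloor m/r_p\rfloor)$ is the number of $j\in\{1,2,3,4\}$ with $r_p\le m/j$. This gives
$$\begin{aligned}
4m\log\frac n{60}&\le4\log(60n^2)+\sum_{j=1}^4\ \sum_{\substack{1\le i\le m/j\\2\nmid i}}f(n-i)\\
&\le4\log(60n^2)+f^*(n)\sum_{j=1}^4\frac{m/j+1}2\\
&=4\log(60n^2)+\left(\frac{25}{24}m+2\right)f^*(n).
\end{aligned}$$
Hence, when $m_0$ and $X$ are large and $X/\log X<n\le X$,
$$f^*(n)\ge\left(\frac{96}{25}-\varepsilon\right)\log X.$$
By Lemma 4.2 this holds for at most $(1+o(1))X/(96/25-\varepsilon)$ odd integers $n\le X$.

Since $\varepsilon$ is arbitrary, $\widetilde B_n(x)$ is reducible for at most
$$\left(\frac{25}{96}+o(1)\right)X=\left(\frac{25}{48}+o(1)\right)\frac X2$$
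odd integers $n\le X$. This proves (ii). ∎

*Remark 4.1.* For Euler polynomials, Lemma 2.1 supplies the value $1$, so no prime can divide the value of a factor. For Bernoulli polynomials, the primes dividing $Dn$ can do so. This is why our argument reaches every $n$ in Theorem 1.1 but not in Theorem 1.2.
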